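\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\setlist[enumerate,1]{wide,label=\textnormal{\textbf{(\roman*)}},labelindent=0pt,itemsep=.05in}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Unique ergodicity in the whole space]{Unique ergodicity and relaxation time\\ for stochastic heat equations with multi-well drift\\ in the whole space}
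\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic heat equation on $\R^d$, $d\ge1$, with a drift which is dissipative at infinity only, a bounded and uniformly positive diffusion coefficient, and a homogeneous Gaussian noise which is white in time. Invariant measures are known to exist. We prove uniqueness, and exponential mixing uniformly over all initial data, in two regimes. The first is strong noise, with an arbitrary potential. The second is weak noise, with any potential having a single deepest well. In that regime the invariant measure concentrates on the deepest well, whatever the diffusion coefficient. For a double well and all but countably many external fields, the relaxation time at noise intensity $\ep$ is $\exp\big(\frac{\Gamma+o(1)}{(d+1)\ep^2}\big)$, where $\Gamma$ is the action needed to nucleate a droplet. No reversibility is used, and long-range correlations such as Riesz kernels are allowed.
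\end{abstract}
\maketitle

\section{Introduction}

The ergodic theory of a stochastic PDE starts with two questions: is there an invariant measure, and is there only one? For reaction-diffusion equations on bounded domains both are well understood \cite{DPZ}. In the whole space the second question changes nature. An infinite system may remember its initial condition for ever, however nondegenerate the noise is, as the Ising model does at low temperature.

This paper addresses the second question for the equation
\begin{equation}\label{eq:she}
\partial_t u=\tfrac12\Delta u+f(u)+\ep\,\sigma(u)\dot W,\qquad t>0,\ x\in\R^d .
\end{equation}
Here $\ep>0$, the noise $\dot W$ is white in time with spatial covariance $\Lambda$, and $f=-F'$ for a potential $F$ with any number of wells. The model case is the Allen--Cahn drift in an external field, $f(u)=u-u^3+h$.

\subsection{Prior results}
We group the related literature in three families.
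\begin{enumerate}
\item \emph{Existence.} Invariant measures on unbounded domains were constructed by Eckmann and Hairer \cite{EH} for a smooth additive noise, and by Assing and Manthey \cite{AM} for nuclear noises and for white noise on the line. Ashkarian and Tindel \cite{AT}, building on Salins \cite{S}, recently obtained existence for \eqref{eq:she} in every dimension under the strong Dalang condition. They leave uniqueness and convergence open. Their paper is our starting point.
\item \emph{Uniqueness.} The classical argument in the whole space is a contraction estimate \cite{DPZ,MSY}, which needs a strong enough damping and excludes several wells. See \cite{SZZ} for recent results with space-time white noise. Beyond the convex case, uniqueness is known for the $\Phi^4$ dynamics at high temperature \cite{BDW,DHYZ}. These dynamics are reversible for a Gibbs measure, whereas no such measure is known for \eqref{eq:she} with a general colored or multiplicative noise. If $\sigma$ vanishes at a zero of $f$, uniqueness can fail even on a torus \cite{KKMS}. On bounded domains, the weak noise behavior of invariant measures is governed by a quasi-potential, which depends on $\sigma$ and on the noise \cite{CR}.
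\item \emph{Lattice models.} For attractive spin systems, Holley \cite{Ho} and Aizenman and Holley \cite{AH} showed that convergence faster than $t^{-d}$ is automatically exponential. For the kinetic Ising model in infinite volume, metastable states decay by nucleation and growth, and the logarithm of the relaxation time is the nucleation barrier divided by $d+1$. This was proved in the plane by Dehghanpour and Schonmann \cite{DS} and by Schonmann and Shlosman \cite{SS}. The principle that an extended system selects its phase through the motion of fronts is due to Pomeau \cite{Po}.
\end{enumerate}

\subsection{Our contribution}
The precise assumptions are in Section~\ref{sec:assump}. They allow every nonzero noise of \cite{AT}, every Lipschitz $\sigma$ with $0<\sigma_-\le\sigma\le\sigma_+<\infty$, and every polynomial $f$ of odd degree at least $3$ with negative leading coefficient.

Fix $\theta>0$, and let $C_\theta$ be the space of continuous functions which are $o(|x|^\theta)$ at infinity, with the weighted supremum norm. We write $u^\phi$ for the solution started from $\phi\in C_\theta$, all solutions being driven by the same noise, and we set
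\begin{equation}\label{eq:rho}
\varrho(t):=\sup_{\phi,\phi'\in C_\theta}\ \sup_{x\in\R^d}\E\big|u^\phi(t,x)-u^{\phi'}(t,x)\big| .
\end{equation}
We call \eqref{eq:she} \emph{exponentially mixing} if $\varrho$ decays exponentially. In that case there is exactly one invariant probability measure $\mu_\ep$ on $C_\theta$, it attracts all initial data at the rate $\varrho$, and all solutions synchronize (see Lemma~\ref{lem:rho}).

Our first result says that mixing can be checked at a single time.

\begin{theorem}\label{thm:crit}
Let Assumptions~\ref{as:noise} and~\ref{as:coef} hold, and let $\ep\Lip(\sigma)\le L$. There is a constant $c_*>0$, depending only on $d$, $\Lambda$, $L$ and the constant $\kappa$ in \eqref{eq:f}, such that the following holds.
\begin{enumerate}
\item If $T^d\varrho(T)\le c_*\,\ep\sigma_-$ for some $T\ge1$, then $\varrho(t+T+2)\le\frac12\varrho(t)$ for all $t>0$.
\item Equation \eqref{eq:she} is exponentially mixing as soon as $\ep\sigma_-$ exceeds a constant depending only on $d,\Lambda,f,L$. In particular this holds for an additive noise and all large $\ep$.
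\end{enumerate}
\end{theorem}

We turn to weak noise, and suppose that $F$ has a unique global minimizer $b$. A \emph{control} is a bounded, measurable, compactly supported function $\psi$ on $\R_+\times\R^d$. Its action and its controlled equation are
\begin{equation}\label{eq:control}
I(\psi)=\frac12\int_0^\infty\!\!\iint\psi(s,x)\Lambda(x-y)\psi(s,y)\,dx\,dy\,ds,
\qquad
\partial_tv=\tfrac12\Delta v+f(v)+\sigma(v)\,\Lambda*\psi .
\end{equation}
Let $a_-$ and $a_+$ be the smallest and the largest zeros of $f$. We denote by $\Gamma^\uparrow$ the infimum of $I(\psi)$ over the controls for which the solution started from $v\equiv a_-$ satisfies $\liminf_{t\to\infty}v\ge b$, locally uniformly in space. We define $\Gamma^\downarrow$ in the same way, starting from $a_+$ and requiring $\limsup_{t\to\infty} v\le b$. The \emph{nucleation barrier} is $\Gamma:=\max\{\Gamma^\uparrow,\Gamma^\downarrow\}$.

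\begin{theorem}\label{thm:weak}
Let Assumptions~\ref{as:noise}, \ref{as:coef} and~\ref{as:weak} hold. Then $\Gamma<\infty$, and for every $\gamma>\Gamma/(d+1)$ and all small $\ep$ we have
\begin{equation}\label{eq:rate}
\varrho(t)\le\exp\big(-t\,e^{-\gamma/\ep^2}\big),\qquad t\ge e^{\gamma/\ep^2}.
\end{equation}
In particular the invariant measure $\mu_\ep$ is unique. Moreover, under $\mu_\ep$ the field converges in probability to the constant $b$ as $\ep\to0$, locally uniformly.
\end{theorem}

Thus the selected well depends on $F$ alone, and not on $\sigma$ or $\Lambda$.

The time scale in \eqref{eq:rate} is optimal for a generic double well. Call $f$ \emph{bistable} if it has exactly three zeros $a<m<b$, all simple, and $F(b)<F(a)$. In that case write $\Gamma(h)$ for the barrier of the drift $f+h$, which is bistable for small $h$.

\begin{theorem}\label{thm:relax}
In addition to the assumptions of Theorem~\ref{thm:weak}, let $f$ be bistable. Then $\Gamma(h)$ is positive and nonincreasing in $h$. Set $\Gamma_*:=\lim_{h\downarrow0}\Gamma(h)$. For $\phi\le a$ and $x\in\R^d$, as $\ep\to0$ we have, in probability,
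\begin{equation*}
u^\phi\big(e^{\gamma/\ep^2},x\big)\longrightarrow
\begin{cases}a,&\text{if }0<\gamma<\Gamma_*/(d+1),\\ b,&\text{if }\gamma>\Gamma/(d+1).\end{cases}
\end{equation*}
Consequently, for all but countably many $h$ such that $f+h$ is bistable, the relaxation time $T_\ep=\inf\{t:\varrho(t)\le(b-a)/2\}$ of the equation with drift $f+h$, where $a,b$ now denote the wells of $f+h$, satisfies
\begin{equation}\label{eq:avrami}
\lim_{\ep\to0}\ep^2\log T_\ep=\frac{\Gamma(h)}{d+1}.
\end{equation}
\end{theorem}

For $f(u)=u-u^3+h$ and a Riesz kernel, we thus get uniqueness in every dimension for all $h$ at strong additive noise, and for all $h\neq0$ at weak noise.

Let us state what is not proved. Intermediate noise intensities are only covered by the conditional statement in Theorem~\ref{thm:crit}. Two equally deep wells at weak noise are not covered, and for $d\ge2$ one expects uniqueness to fail there. Finally, we expect the exceptional set in Theorem~\ref{thm:relax} to be empty, but we do not show it.

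\subsection{Methodology}
The lattice proofs rely on exact coalescence of coupled copies, on spatial independence and on a Gibbs measure. None of these is available here. We replace them as follows.
\begin{enumerate}
\item \emph{Smoothing for monotone observables.} The noise may be too smooth for a strong Feller property. However, a positive perturbation of the initial condition can always be \emph{dominated} by a shift of the noise. This gives a gradient bound for increasing observables, from which the analogue of \cite{Ho,AH} follows. The argument uses a coupling by change of measure \cite{W}. Order was used as a substitute for the strong Feller property on bounded domains in \cite{BS}.
\item \emph{Counting defects by their action.} An event of probability at least $e^{-K/\ep^2}$ is produced by a drift of mean action at most $K$, by F\"ollmer's representation \cite{Fo}. Such a drift damages only a bounded number of space-time blocks. No rate of decay is needed for $\Lambda$, and Theorem~\ref{thm:crit} removes the need for a multiscale analysis.
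\item \emph{Nucleation without independence.} The factor $d+1$ requires exponentially many nucleation attempts in space. We handle their correlations with a mixture of Cameron--Martin shifts.
\item \emph{A small field dominates a slow translation.} This shows that subcritical droplets disappear in a bounded time, which gives the lower bound on $T_\ep$.
\end{enumerate}

\subsection{General notation}
We write $G(t,x)$ for the heat kernel of $\frac12\Delta$, $H_t$ for its semigroup, and $\mathcal P_t$ for the transition semigroup of \eqref{eq:she}. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. We set $\square_j=j+[0,1]^d$ for $j\in\Z^d$, and $\osc\Phi=\sup\Phi-\inf\Phi$. Constants $C,c$ may change from line to line.

\subsection{Outline of the paper}
Section~\ref{sec:setting} contains the assumptions and the comparison tools. Theorem~\ref{thm:crit} is proved in Section~\ref{sec:crit}. Section~\ref{sec:invasion} shows that the deepest well invades the space. Theorems~\ref{thm:weak} and~\ref{thm:relax} are proved in Sections~\ref{sec:unique} and~\ref{sec:relax}. Four auxiliary lemmas are proved in Appendix~\ref{app}.

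\section{Setting and comparison principles}\label{sec:setting}

\subsection{Noise model and standing assumptions}\label{sec:assump}

\begin{assumption}\label{as:noise}
The noise is centered Gaussian, with covariance $\delta(t-s)\Lambda(x-y)$. The function $\Lambda$ is nonnegative, nonnegative definite, tempered and not a.e.\ zero. Its spectral measure satisfies $\int(1+|\xi|^{2(1-\eta)})^{-1}\hat\Lambda(d\xi)<\infty$ for some $\eta\in(0,1)$.
\end{assumption}

Let $\cH$ be the Hilbert space generated by $\langle\varphi,\varphi'\rangle_\cH=\iint\varphi(x)\Lambda(x-y)\varphi'(y)\,dx\,dy$. We write $I(\psi)=\frac12\int\|\psi(s)\|_\cH^2ds$ for every $\psi\in L^2(\R_+;\cH)$. Positivity of $\Lambda$ and of $\hat\Lambda$ gives
\begin{equation}\label{eq:H}
|\varphi|\le\varphi'\ \Longrightarrow\ \|\varphi\|_\cH\le\|\varphi'\|_\cH,
\qquad
H_t\Lambda(x)\le H_t\Lambda(0)\le C(1+t^{\eta-1}).
\end{equation}
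Note also that $\|G(t,\cdot)\|_\cH^2=H_{2t}\Lambda(0)$, and that $\Lambda*\psi$ is bounded for every control $\psi$.

\begin{assumption}\label{as:coef}
The function $\sigma$ is Lipschitz and $0<\sigma_-\le\sigma\le\sigma_+<\infty$. The drift $f$ is $C^1$, and there are $\nu>1$ and $\kappa,c_0,C>0$ such that
\begin{equation}\label{eq:f}
|f(u)|\le C(1+|u|^\nu),\qquad f(u+y)-f(u)\le\kappa y-c_0y^\nu\qquad(u\in\R,\ y\ge0).
\end{equation}
\end{assumption}

The next assumption is only used from Section~\ref{sec:invasion} on.

\begin{assumption}\label{as:weak}
The potential $F$ has a unique global minimizer $b$, and $f'(b)<0$. Moreover $\int_{B(x,1)}\Lambda\to0$ as $|x|\to\infty$.
\end{assumption}

All three assumptions are preserved by the change $u\to-u$. Every one-sided statement below therefore has a mirror image.

We quote three facts from \cite{AT}. First, for $\phi\in C_\theta$ equation \eqref{eq:she} has a unique mild solution with continuous paths in $C_\theta$. It is Markov, and $\sup_{t\le T}|u(t)|_{C_\theta}$ has moments of all orders \cite[Sections 2.4--2.5]{AT}. Second, there is an invariant probability measure on $C_\theta$ \cite[Theorem 1.1]{AT}. Third, for a predictable field $Y$ set $Z^Y_s(t,x)=\int_s^t\int G(t-r,x-y)Y(r,y)W(dr,dy)$. Then for $q'>q\ge0$, $T>0$ and all large $p$,
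\begin{equation}\label{eq:conv}
\Big\|\sup_{t\in[s,s+T]}\sup_x\frac{|Z^Y_s(t,x)|}{(1+|x-x_0|)^{q'}}\Big\|_p\le C\sup_{r,y}\frac{\|Y(r,y)\|_p}{(1+|y-x_0|)^q},
\end{equation}
with $C$ independent of $s$, $x_0$ and $Y$ \cite[Proposition 3.1]{AT}.

Given a solution $u$, we write $\zeta_s=\ep Z_s^{\sigma(u)}$. Since $\sigma$ is bounded, \eqref{eq:conv} yields
\begin{equation}\label{eq:zeta}
\Big\|\sup_{t\in[s,s+T]}\sup_x\frac{|\zeta_s(t,x)|}{1+|x-x_0|}\Big\|_p\le C_{p,T}\,\ep ,
\end{equation}
uniformly in the initial condition. The analogous bound for a drift follows from \eqref{eq:H} and the Cauchy--Schwarz inequality. For any field $u$ and $t\le s+T$, it reads
\begin{equation}\label{eq:CS}
\Big|\int_s^t\big\langle G(t-r,x-\cdot)\sigma(u(r)),\psi(r)\big\rangle_\cH\,dr\Big|\le C_T\sqrt{I(\psi)} .
\end{equation}

\subsection{Order preservation}
Call a random field \emph{tempered} if each of its moments grows at most polynomially in $x$, locally uniformly in $t$. The following is a variant of the usual comparison principle (see \cite{CH}). It is proved in Appendix~\ref{app}.

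\begin{lemma}\label{lem:pos}
Let $w$ be a continuous mild solution of
\begin{equation}\label{eq:lin}
\partial_tw=\tfrac12\Delta w+Vw+g+Bw\dot W,
\end{equation}
where $V,g,B$ are predictable and $w,Vw,g$ are tempered. If $V\le\kappa$, $|B|\le L$, $g\ge0$ and $w(0)\ge0$, then $w\ge0$.
\end{lemma}

If $g\ge0$ only holds up to a stopping time, so does the conclusion: switch off $V,g,B$ after that time. The difference of two solutions of \eqref{eq:she} solves \eqref{eq:lin}, with $V$ and $B$ the divided differences of $f$ and $\ep\sigma$.

\begin{lemma}\label{lem:rho}
The following statements hold.
\begin{enumerate}
\item The solution $u^\phi$ is nondecreasing in $\phi$, and
\begin{equation}\label{eq:L1}
\E|u^\phi(t,x)-u^{\phi'}(t,x)|\le e^{\kappa t}H_t|\phi-\phi'|(x).
\end{equation}
\item With constant initial data $\pm n$, we have $\varrho(t)=\lim_{n}\E[u^n(t,0)-u^{-n}(t,0)]$. The function $\varrho$ is finite and nonincreasing on $(0,\infty)$, and $\varrho(1)\le C_0$ for a constant $C_0$ depending only on $f$.
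\item If $\varrho(t)\to0$, the invariant measure $\mu_\ep$ is unique. If $\Phi$ is a bounded Lipschitz function of finitely many point values, then $\sup_\phi|\mathcal P_t\Phi(\phi)-\mu_\ep(\Phi)|\le C_\Phi\varrho(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Monotonicity is Lemma~\ref{lem:pos}. For ordered data, \eqref{eq:L1} follows by taking expectations in the mild equation. In general one uses $\phi\wedge\phi'$ and $\phi\vee\phi'$.

By \eqref{eq:L1}, the supremum in \eqref{eq:rho} may be restricted to bounded data, which gives the formula for $\varrho$. The expectation $y(t)=\E[u^n(t,x)-u^{-n}(t,x)]$ does not depend on $x$. By \eqref{eq:f} and Jensen's inequality, $y'\le\kappa y-c_0y^\nu$. This bounds $y(t)$ uniformly in $n$. The Markov property shows that $\varrho$ is nonincreasing.

Finally, $|\mathcal P_t\Phi(\phi)-\mathcal P_t\Phi(\phi')|\le C_\Phi\varrho(t)$. We integrate in $\phi'$ against an invariant measure, and note that such functions $\Phi$ determine measures on $C_\theta$.
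\end{proof}

\subsection{A local comparison principle}
Let $g$ be bounded and $\omega\ge0$. A continuous function $u$ on a space-time cylinder is an \emph{$\omega$-solution with forcing $g$} if $u=U+\zeta$, with $U$ continuous, $|\zeta|\le\omega$ and
\begin{equation*}
\partial_tU=\tfrac12\Delta U+f(u)+\sigma(u)g
\end{equation*}
in the sense of distributions. With $\ge$ or $\le$ in place of equality, we speak of $\omega$-supersolutions or $\omega$-subsolutions. We omit $\omega$ or $g$ when it is zero. A solution of \eqref{eq:she} is an $\omega$-solution on every cylinder starting at time $s$ on which $|\zeta_s|\le\omega$.

The superlinear damping screens the exterior of a cylinder completely. This is the content of the next lemma, also proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:local}
On $[0,T]\times B(x_0,R)$, let $u$ be an $\omega$-supersolution and $v$ a subsolution, with the same forcing $g$. Set $\beta=2/(\nu-1)$ and $\kappa_g=\kappa+\Lip(\sigma)\|g\|_\infty$. Then on $(0,T]\times B(x_0,R/2)$ we have
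\begin{equation*}
v-u\le Ce^{2\kappa_gt}\Big(\omega+R^{-\beta}+\min\Big\{t^{-\beta/2},\ \sup_{B(x_0,R)}(v(0)-u(0))_+\Big\}\Big),
\end{equation*}
where $C$ depends only on $d,\nu,c_0$.
\end{lemma}

Taking $v\equiv a_-$, we find a constant $M$ with $-M<a_-$ such that, for $R\ge1$,
\begin{equation}\label{eq:M}
\text{every $1$-solution on $[0,1]\times B(x_0,R)$ satisfies $u(1)\ge-M$ on $B(x_0,R/2)$.}
\end{equation}

\section{A finite time criterion for mixing}\label{sec:crit}

In this section $\ep\Lip(\sigma)\le L$, and the constants depend only on $d,\Lambda,\kappa,L$. We need one estimate on the linear equation, whose proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:smooth}
Let $w$ be as in Lemma~\ref{lem:pos} on the time interval $[0,2)$. Suppose that $g=0$ and that $w(0)=\xi$ is deterministic and compactly supported. Then for all $p\ge2$,
\begin{equation*}
\sum_{j\in\Z^d}\Big\|\sup_{[1,2)\times\square_j}w\Big\|_p\le C_p\int\xi .
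\end{equation*}
\end{lemma}

\begin{proposition}\label{prop:feller}
Let $\Phi\colon C_\theta\to\R$ be bounded, measurable and nondecreasing. Let $\phi\in C_\theta$, and let $\xi\ge0$ be continuous with compact support. Then
\begin{equation*}
\mathcal P_2\Phi(\phi+\xi)-\mathcal P_2\Phi(\phi)\le\frac{C}{\ep\sigma_-}\,\osc(\Phi)\int\xi .
\end{equation*}
\end{proposition}

\begin{proof}
Write $u'=u^{\phi+\xi}$ and $\vartheta(t)=\min\{1,2-t\}$.

\step{Step 1: A process which catches up with $u'$} On $[0,2)$, let $v$ solve
\begin{equation*}
\partial_tv=\tfrac12\Delta v+f(v)+\one_{\{t>1\}}\frac{u'-v}{\vartheta(t)}+\ep\sigma(v)\dot W,\qquad v(0)=\phi .
\end{equation*}
The additional drift is affine in $v$, so that the Picard scheme of \cite{AT} applies on compact subintervals. The field $w=(u'-v)/\vartheta$ solves \eqref{eq:lin} with $g=0$ and $w(0)=\xi$. Hence $w\ge0$, and Lemma~\ref{lem:smooth} applies to it. In particular $v(t,x)\to u'(2,x)$ almost surely as $t\to2$. The additional drift of $v$ equals $\one_{\{t>1\}}w$.

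\step{Step 2: Domination by a shift of the noise} The function $H_1\Lambda$ is continuous and positive. We can thus choose a multiple $\psi_0$ of $G(1,\cdot)$ such that $\Lambda*\psi_0\ge\one_{\square_0}$. Set
\begin{equation*}
\psi(t)=\frac{\one_{\{1<t<2\}}}{\ep\sigma_-}\sum_j\Big(\sup_{\square_j}w(t)\Big)\psi_0(\cdot-j).
\end{equation*}
This process is predictable and $\ep\sigma_-\Lambda*\psi\ge w$ for $t\in(1,2)$. By Lemma~\ref{lem:smooth},
\begin{equation*}
J:=\E\int_0^2\|\psi(t)\|_\cH^2\,dt\le\Big(\frac C{\ep\sigma_-}\int\xi\Big)^2 .
\end{equation*}
Switch $\psi$ off at the first time $\tau$ at which $\int_0^t\|\psi\|_\cH^2$ exceeds $1$. Then $\bP(\tau<2)\le J$.

By Girsanov's theorem, $\dot W+\Lambda*\psi$ is a noise of the original law under an equivalent probability $\bQ$. The entropy of $\bP$ relative to $\bQ$ is at most $J/2$. Let $\tilde u$ be the solution of \eqref{eq:she} driven by this noise and started from $\phi$. Under $\bP$ it solves \eqref{eq:she} with the additional drift $\ep\sigma(\tilde u)\Lambda*\psi$. Up to time $\tau$ this drift is at least that of $v$. Lemma~\ref{lem:pos} gives $\tilde u\ge v$ up to time $\tau$. Therefore $\tilde u(2)\ge u'(2)$ on the event $\{\tau\ge2\}$.

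\step{Step 3: Conclusion} We have $\E_\bQ\Phi(\tilde u(2))=\mathcal P_2\Phi(\phi)$. Since $\Phi$ is nondecreasing, Step~2 and Pinsker's inequality give
\begin{equation*}
\mathcal P_2\Phi(\phi+\xi)-\mathcal P_2\Phi(\phi)\le\osc(\Phi)\min\big\{1,\,J+\tfrac12\sqrt J\big\}\le2\osc(\Phi)\sqrt J.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
The function $\Phi(\phi)=\E u^\phi(T,0)$ is nondecreasing, and $\osc\Phi\le\varrho(T)$. Choose $A=A(d,\kappa)$ such that, with $R=AT$,
\begin{equation*}
e^{\kappa(T+2)}\int_{|y|>R}G(T+2,y)\,dy\le\tfrac14\qquad\text{for all }T\ge1 .
\end{equation*}
Let $\chi$ be continuous with $\one_{B(0,R)}\le\chi\le\one_{B(0,2R)}$. For $\phi\le\phi'$, we apply Proposition~\ref{prop:feller} to $\xi=\chi(\phi'-\phi)$, and \eqref{eq:L1} to the pair $\phi+\xi\le\phi'$. This gives
\begin{equation*}
\mathcal P_2\Phi(\phi')-\mathcal P_2\Phi(\phi)\le\int\Big(\frac{C\varrho(T)}{\ep\sigma_-}\one_{\{|y|\le2R\}}+e^{\kappa(T+2)}G(T+2,y)\one_{\{|y|>R\}}\Big)(\phi'-\phi)(y)\,dy .
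\end{equation*}
Now take $\phi=u^{-n}(t)$ and $\phi'=u^n(t)$, average, and let $n\to\infty$. By the Markov property and Lemma~\ref{lem:rho},
\begin{equation*}
\varrho(t+T+2)\le\Big(\frac{CT^d\varrho(T)}{\ep\sigma_-}+\frac14\Big)\varrho(t).
\end{equation*}
This proves (i). Item (ii) follows by taking $T=1$, since $\varrho(1)\le C_0$.
\end{proof}

\section{Invasion by the deepest well}\label{sec:invasion}

From now on Assumption~\ref{as:weak} is in force. We fix any $\delta>0$ small enough that $f'\le-c_b<0$ on $[b-2\delta,b+2\delta]$. The aim of this section is the following estimate.

\begin{proposition}\label{prop:inv}
We have $\Gamma^\uparrow<\infty$. Let $\gamma>\Gamma^\uparrow/(d+1)$ and $K>0$. There is a constant $C_K$ such that the following holds for small $\ep$, uniformly in $\phi\in C_\theta$ and $t_0\ge e^{\gamma/\ep^2}$. With probability at least $1-e^{-K/\ep^2}$,
\begin{equation*}
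\mathrm{Leb}\Big\{t\in[t_0,t_0+\ep^{-3}]:\ \inf_{|x|\le\ep^{-4}}u^\phi(t,x)<b-2\delta\Big\}\le C_K .
\end{equation*}
\end{proposition}

It is essential that $K$ is arbitrary, since we have to beat the factor $T^d$ of Theorem~\ref{thm:crit} at an exponentially large time.

\subsection{Block dynamics}
We start from a classical deterministic fact (compare \cite{AW}), proved in Appendix~\ref{app}. Recall the constant $M$ of \eqref{eq:M}.

\begin{lemma}\label{lem:sub}
There is a continuous function $\underline v$ with values in $[-M,b)$, equal to $-M$ outside a ball and larger than $b-\delta$ on $\square_0$, with the following property. The solution $v$ of $\partial_tv=\frac12\Delta v+f(v)$ started from $\underline v$ is nondecreasing in time and converges locally uniformly to $b$.
\end{lemma}

Fix $b_0\in(\max\underline v,b)$. Given parameters $R_0,T,R_1,\omega$, we say that the site $(k,j)\in\mathbb N\times\Z^d$ is \emph{wet} if $u(kT)\ge b_0$ on $B(j,R_0)$. Otherwise it is \emph{dry}. We say that the block $(k,j)$ is \emph{good} if $|\zeta_{kT}|\le\omega$ on $[kT,(k+1)T]\times B(j,R_1)$. Otherwise it is \emph{bad}.

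\begin{lemma}\label{lem:block}
The parameters can be chosen, independently of $\ep$ and with $T\ge2$, so that the following holds. If $(k,j)$ is wet and good, then $(k+1,j')$ is wet for all $|j'-j|_\infty\le1$, and $u\ge b-2\delta$ on $[kT,(k+1)T]\times\square_j$.
\end{lemma}

\begin{proof}
Take $(k,j)=(0,0)$. The constant $b_0$ is a subsolution. By Lemma~\ref{lem:local}, for $R_0$ large and $\omega$ small we have $u\ge\max\underline v$ on $[0,1]\times B(0,R_0/2)$. We also take $R_0$ so large that $\underline v=-M$ outside $B(0,R_0/2)$. Together with \eqref{eq:M}, this gives $u(1)\ge\underline v$ on $B(0,R_1/2)$.

With $v$ as in Lemma~\ref{lem:sub}, choose $T$ such that $v(T-1)\ge(b_0+b)/2$ on $B(0,R_0+\sqrt d)$. Finally choose $R_1$ large and $\omega$ small. By Lemma~\ref{lem:local} we then have $u(t)\ge v(t-1)-(b-b_0)/2$ on $[1,T]\times B(0,R_0+\sqrt d)$. Both claims follow, since $v\ge\underline v$ and $b-b_0<\delta$.
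\end{proof}

\subsection{Bad blocks are few}
We use the following consequence of Girsanov's theorem, which goes back to F\"ollmer \cite{Fo}.

\begin{lemma}\label{lem:tilt}
Let $A$ be an event depending on the noise over a finite time interval, with $\bP(A)\ge e^{-K/\ep^2}$. There are an equivalent probability $\bQ$ and a predictable $\cH$-valued process $\psi$ such that $\bQ(A)\ge(1+\ep)^{-1}$, $\E_\bQ I(\psi)\le K$, and $\dot W-\ep^{-1}\Lambda*\psi$ is a noise of the original law under $\bQ$. Consequently
\begin{equation}\label{eq:split}
\zeta_s(t,x)=\tilde\zeta_s(t,x)+\int_s^t\big\langle G(t-r,x-\cdot)\sigma(u(r)),\psi(r)\big\rangle_\cH\,dr,
\end{equation}
where $\tilde\zeta_s$ satisfies \eqref{eq:zeta} under $\bQ$.
\end{lemma}

\begin{proof}
Let $d\bQ/d\bP$ be proportional to $\one_A+\ep\bP(A)$. This density is at most $1/\bP(A)$, so the entropy of $\bQ$ relative to $\bP$ is at most $K/\ep^2$. By martingale representation, the density is the stochastic exponential of $\ep^{-1}\int\psi\,dW$ for some predictable $\psi$. The entropy then equals $\ep^{-2}\E_\bQ I(\psi)$.
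\end{proof}

\begin{lemma}\label{lem:few}
For every $K>0$ there is an integer $N$ with the following property. Let $p>0$, and let $\ep$ be small enough. For every initial condition and every set $S$ of at most $\ep^{-p}$ blocks, the probability that $S$ contains at least $N$ bad blocks is at most $e^{-K/\ep^2}$.
\end{lemma}

\begin{proof}
Suppose that this event $A$ has a larger probability, and apply Lemma~\ref{lem:tilt}. By \eqref{eq:zeta} with a high moment, $|\tilde\zeta_{kT}|\le\omega/2$ on all blocks of $S$ with $\bQ$-probability tending to $1$. Also $\bQ(I(\psi)\le2K)\ge1/2$. We can therefore fix an outcome in $A$ with both properties.

Given $D>2R_1$, select $n\ge N(2D+1)^{-d}$ bad blocks $(k_i,j_i)$ such that $|j_i-j_{i'}|_\infty>D$ whenever $k_i=k_{i'}$ and $i\ne i'$. By \eqref{eq:split}, each of them contains a point $(t_i,x_i)$ such that
\begin{equation*}
\Big|\int\langle\varphi_i\sigma(u),\psi\rangle_\cH\,dr\Big|\ge\frac\omega2,\qquad\text{where}\quad\varphi_i(r,y)=G(t_i-r,x_i-y)\one_{[k_iT,t_i]}(r).
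\end{equation*}
We sum these inequalities with suitable signs. The Cauchy--Schwarz inequality and \eqref{eq:H} give
\begin{equation*}
\frac{n^2\omega^2}4\le4K\sigma_+^2\int\Big\|\sum_i\varphi_i\Big\|_\cH^2dr\le4K\sigma_+^2\big(Cn+n^2\varpi(D)\big),
\end{equation*}
where $\varpi(D)=\sup_{|x|\ge D-2R_1}\int_0^{2T}H_r\Lambda(x)\,dr$. By Assumption~\ref{as:weak}, $H_r\Lambda$ vanishes at infinity for each $r>0$. Thus $\varpi(D)\to0$ as $D\to\infty$, by \eqref{eq:H} and dominated convergence. Choose $D$ with $4K\sigma_+^2\varpi(D)\le\omega^2/8$. Then $n\le32CK\sigma_+^2/\omega^2$, which is a contradiction if $N$ is large.
\end{proof}

\subsection{Nucleation}
We first check that $\Gamma^\uparrow<\infty$. Choose $A>0$ so large that the solution of $y'=f(y)+\sigma_-A$, $y(0)=a_-$, satisfies $y(1)>b$. Take a control $\psi\ge0$ with $\Lambda*\psi\ge A$ on $[0,1]\times B(0,R)$. The controlled solution started from $a_-$ stays above $a_-$. For large $R$, it is above $b$ on $B(0,R/2)$ at time $1$, by Lemma~\ref{lem:local} applied to the drift $f+\sigma_-A$. It is thus above $\underline v$, and Lemma~\ref{lem:sub} shows that $\psi$ is admissible in the definition of $\Gamma^\uparrow$.

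\begin{lemma}\label{lem:nuc}
Let $\gamma_1>\Gamma^\uparrow/(d+1)$, $r\in\mathbb N$ and $\tau=\lceil e^{\gamma_1/\ep^2}\rceil$. There are $n_0\in\mathbb N$ and $c>0$ such that the following holds for small $\ep$ and every initial condition. With probability at least $e^{c/\ep^2}/\tau$, there is $z\in\Z^d$ with $|z|_\infty\le\tau$ such that all the sites $(n_0,j)$ with $|j-z|_\infty\le r$ are wet.
\end{lemma}

\begin{proof}
Call this event $A$.

\step{Step 1: One attempt} Choose an admissible control $\psi$ and $s\in(0,1]$ such that $I:=I(\psi)$ satisfies $(1+s)I<(d+1)\gamma_1$. The uncontrolled solution started from the constant $-M$ converges to $a_-$. Hence, after delaying $\psi$ by a long enough time, there is $n_0$ with the following property: the control vanishes on $[0,1]$, and the controlled solution started from $-M$ at time $1$ is at least $(b_0+b)/2$ on $B(0,R_0+r\sqrt d)$ at time $n_0T$.

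Let $\psi_z$ be the translate of $\psi$ by $z$, and let $\bQ_z$ have density
\begin{equation*}
\mathcal L_z=\exp\Big(\ep^{-1}\int\psi_z\,dW-\ep^{-2}I\Big).
\end{equation*}
Fix any $\omega'>0$ and any cylinder centered at $z$. Under $\bQ_z$, the field $u$ is an $\omega'$-solution with forcing $\Lambda*\psi_z$ on this cylinder with probability tending to $1$. By \eqref{eq:M} and Lemma~\ref{lem:local}, we get $\bQ_z(A)\ge1/2$ for $|z|_\infty\le\tau$, uniformly in the initial condition.

\step{Step 2: Many attempts} By Assumption~\ref{as:weak}, there is $D$ such that $\int\langle\psi_z,\psi_{z'}\rangle_\cH\,dt\le\gamma_1/2$ whenever $|z-z'|\ge D$. Take $n\ge c\tau^d$ points $z$ in the cube $\{|z|_\infty\le\tau\}$, at mutual distances at least $D$. Set $\bar{\mathcal L}=n^{-1}\sum_z\mathcal L_z$. Using subadditivity of $y\mapsto y^s$ and Jensen's inequality under $\bQ_z$, we obtain
\begin{align*}
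\E\bar{\mathcal L}^{1+s}=\frac1n\sum_z\E[\mathcal L_z\bar{\mathcal L}^s]
&\le\max_z\Big\{n^{-s}\E\mathcal L_z^{1+s}+\Big(\frac1n\sum_{z'\neq z}\E[\mathcal L_z\mathcal L_{z'}]\Big)^s\Big\}\\
&\le n^{-s}e^{s(1+s)I/\ep^2}+e^{s\gamma_1/(2\ep^2)}.
\end{align*}
By Step~1 and H\"older's inequality, $\frac12\le\E[\bar{\mathcal L}\one_A]\le(\E\bar{\mathcal L}^{1+s})^{1/(1+s)}\bP(A)^{s/(1+s)}$. Therefore
\begin{equation*}
\bP(A)\ge c_s\min\big\{\tau^de^{-(1+s)I/\ep^2},\ e^{-\gamma_1/(2\ep^2)}\big\},
\end{equation*}
and the claim follows from the choice of $s$ and $\psi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:inv}}
Fix $\gamma_1\in(\Gamma^\uparrow/(d+1),\gamma)$, and let $\tau$ be as in Lemma~\ref{lem:nuc}. Set $\ell=\lceil\ep^{-3}\rceil$. For small $\ep$ we have $3\tau\ell T\le e^{\gamma/\ep^2}$. By the Markov property and the uniformity in $\phi$, it suffices to treat $t_0=3\tau\ell T$.

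\step{Step 1: Two likely events} The $i$-th \emph{window} consists of the steps $i\ell\le k<(i+1)\ell$. The \emph{box} $(i,z)$ is the set of blocks $(k,j)$ of that window with $|j-z|_\infty\le2\ell^2$. Let $N$ be given by Lemma~\ref{lem:few} for the exponent $K+(d+1)\gamma$. Let $E_1$ be the event that every box with $i\le3\tau$ and $|z|_\infty\le\tau$ contains fewer than $N$ bad blocks. A union bound gives $\bP(E_1^c)\le\frac12e^{-K/\ep^2}$.

Set $r=N$. We say that $(i,z)$ is \emph{seeded} if at most $N$ of the sites $(i\ell,j)$ with $|j-z|_\infty\le r$ are dry. Let $E_2$ be the event that some $(i,z)$ with $1\le i\le\tau$ and $|z|_\infty\le\tau$ is seeded. We apply Lemma~\ref{lem:nuc}, conditionally on the past, to the last $n_0$ steps of each of the first $\tau$ windows. This gives $\bP(E_2^c)\le\exp(-e^{c/\ep^2})$.

From now on we work on $E_1\cap E_2$.

\step{Step 2: Seeds spread} Let $(i,z)$ be seeded. At least $N+1$ of the sites $(i\ell,j)$ with $|j-z|_\infty\le r$ are wet. Since the box $(i,z)$ has fewer than $N$ bad blocks, one of these sites has no bad block above it in the window. By Lemma~\ref{lem:block}, it stays wet throughout the window.

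Call a step $k$ of the window \emph{calm} if the steps $k-2r-1,\dots,k$ belong to the window and contain no bad block of the box. All but at most $(N+1)(2r+2)$ steps are calm. By Lemma~\ref{lem:block} again,
\begin{equation}\label{eq:calm}
\text{at a calm step $k$, all the sites $(k,j)$ with $|j-z|_\infty\le r+1$ are wet.}
\end{equation}
A calm step exists when $\ep$ is small. After it, a site of this cube can only become dry through a bad block in its own column. Hence $(i+1,z')$ is seeded for all $|z'-z|_\infty\le1$.

\step{Step 3: Conclusion} Iterating Step~2, we find that $(3\tau,z)$ is seeded for every $z$ with $|z|_\infty\le\ell^2$. In the window $3\tau$, the single box $(3\tau,0)$ contains all the blocks that Step~2 uses for these $z$. So \eqref{eq:calm} holds for all of them at the calm steps of that box. During such a step, Lemma~\ref{lem:block} gives $u\ge b-2\delta$ on $\{|x|\le\ep^{-4}\}$. The proposition follows with $C_K=(N+1)(2r+2)T$. \qed

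\section{Uniqueness of the invariant measure}\label{sec:unique}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Proposition~\ref{prop:inv} and its mirror image show that $\Gamma<\infty$. Fix $\gamma'\in(\Gamma/(d+1),\gamma)$ and $K>d\gamma'$. Set $t_0=e^{\gamma'/\ep^2}$, $t_1=t_0+\ep^{-3}$ and $R=\ep^{-4}$. All the bounds below are uniform in $n$.

\step{Step 1: The exceptional times} Let $\chi(t)=0$ if $u^{-n}(t)\ge b-2\delta$ and $u^n(t)\le b+2\delta$ on $\{|x|\le R\}$, and $\chi(t)=1$ otherwise. By Proposition~\ref{prop:inv} and its mirror image, there is $C_K$ such that
\begin{equation*}
E:=\Big\{\int_{t_0}^{t_1}\chi\le C_K\Big\}\qquad\text{satisfies}\qquad\bP(E^c)\le2e^{-K/\ep^2}.
\end{equation*}

\step{Step 2: Contraction} The field $w=u^n-u^{-n}\ge0$ solves \eqref{eq:lin} with $g=0$ and
\begin{equation*}
V(t,x)\le-c_b+(\kappa+c_b)\big(\chi(t)+\one_{\{|x|>R\}}\big).
\end{equation*}
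Multiplying $w$ by the adapted factor $\exp(-(\kappa+c_b)\int_{t_0}^t\chi)$ removes the term $\chi$ from this bound. Let $\bar w$ be the expectation of the product. It satisfies $\bar w\le C_0$ by Lemma~\ref{lem:rho}. Duhamel's formula then gives, for $|x|\le R/2$,
\begin{equation*}
\bar w(t_1,x)\le C_0e^{-c_b\ep^{-3}}+C\int_0^{\ep^{-3}}e^{-c_bs}H_s\one_{\{|\cdot|>R\}}(x)\,ds\le Ce^{-c_b\ep^{-3}} .
\end{equation*}
Here we used that $R^2/s\ge\ep^{-5}$. Hence $\E[w(t_1,x)\one_E]\le Ce^{-c_b\ep^{-3}}$ for $|x|\le R/2$. For larger $|x|$ this expectation is at most $C_0$.

\step{Step 3: The criterion} We let the equation run for one more unit of time. On $E$ we use \eqref{eq:L1}, and on $E^c$ we use $\varrho(1)\le C_0$. This yields
\begin{equation*}
\E w(t_1+1,0)\le Ce^{-c_b\ep^{-3}}+C_0\bP(E^c)\le Ce^{-K/\ep^2}.
\end{equation*}
Thus $T'=t_1+1$ satisfies $(T')^d\varrho(T')\le Ce^{(d\gamma'-K)/\ep^2}$. This is smaller than $c_*\ep\sigma_-$ for small $\ep$. By Theorem~\ref{thm:crit}, $\varrho(t)\le2^{-\lfloor(t-T')/(T'+2)\rfloor}$ for $t\ge T'$. Since $\gamma'<\gamma$, this implies \eqref{eq:rate}. Uniqueness follows from Lemma~\ref{lem:rho}.

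\step{Step 4: Selection} Apply Proposition~\ref{prop:inv} and its mirror image to the stationary solution, and average over $[t_0,t_1]$. We get
\begin{equation*}
\mu_\ep\Big(\sup_{|x|\le\ep^{-4}}|\phi(x)-b|>2\delta\Big)\le C\ep^3+2e^{-K/\ep^2}.
\end{equation*}
Since $\delta$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\section{The relaxation time}\label{sec:relax}

In this section $f$ is bistable. For small $h$, we denote by $a_h<m_h<b_h$ the zeros of $f+h$. If $h>0$, then $a_h>a$, $m_h<m$ and $b_h>b$. Since $b$ is the largest zero, $\Gamma^\downarrow=0$ and $\Gamma=\Gamma^\uparrow$. We write $S_t$ for the flow of $\partial_tv=\frac12\Delta v+f(v)$.

We shall use the following observation.
\begin{equation}\label{eq:plateau}
\begin{minipage}{0.85\textwidth}
For each $m'>m_h$ there is $R'$ such that every bounded solution of $\partial_tv=\frac12\Delta v+f(v)+h$ which is at least $m'$ on a ball of radius $R'$ at some time satisfies $\liminf_{t\to\infty}v\ge b_h$, locally uniformly.
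\end{minipage}
\end{equation}
To see this, compare with the spatially constant solution started from $m'$, by means of Lemma~\ref{lem:local} and \eqref{eq:M}. Then apply Lemma~\ref{lem:sub}, all for the drift $f+h$. By comparison and \eqref{eq:plateau}, a control which is admissible for one field is admissible for any larger one. Hence $\Gamma(h)$ is nonincreasing.

\subsection{Subcritical droplets disappear}

\begin{lemma}\label{lem:return}
We have $\Gamma(h)>0$. Moreover, let $h>0$ be small, $0<K'<\Gamma(h)$ and $0<\delta\le a_h-a$. There is an integer $N_1$ with the following property. Let $I(\psi)\le K'$, and let $v$ solve the controlled equation \eqref{eq:control} with drift $f$ and $v(0)\equiv a+\delta$. Then $|v|\le C(K')$, and $\sup_xv(k,x)\le a+\delta/2$ for all but at most $N_1$ integers $k\ge0$.
\end{lemma}

\begin{proof}
By \eqref{eq:CS}, on a time interval of length $T_1$ carrying an action $I_1$, a controlled solution is a $C_{T_1}\sqrt{I_1}$-solution without forcing. Lemma~\ref{lem:local} with $R\to\infty$ therefore gives $|v|\le C(K')$, as well as
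\begin{equation}\label{eq:free}
v(s+T_1)\le S_{T_1}v(s)+C_{T_1}\sqrt{I_1}.
\end{equation}
Choose $T_1$ with $S_{T_1}(a+\delta)\le a+\delta/2$. By \eqref{eq:free}, a control of small enough action keeps $v(kT_1)\le a+\delta$ for all $k$. Thus $\Gamma>0$, and the same argument applies to $f+h$.

\step{Step 1: A uniform return time} We claim that there is an integer $T_1$, independent of $\psi$ and $s$, such that $S_{T_1}v(s)\le a+\delta/4$ for all $s\ge0$.

Set $w(t)=S_tv(s)$. This function is bounded in terms of $K'$, so that $|\nabla w|\le C_1$ for $t\ge1$ by parabolic regularity. Let $\tilde v$ solve the controlled equation with drift $f+h$, initial condition $a_h$ and control $\psi\one_{[0,s]}$. By comparison, $\tilde v(s+t)\ge w(t)$.

For $|e|\le h/C_1$, the function $w(t,x+(t-1)e)$ is a subsolution for the drift $f+h$ on $\{t\ge1\}$. Consequently
\begin{equation*}
\tilde v(s+t,x)\ge\sup\big\{w(t,x+y):\ |y|\le h(t-1)/C_1\big\},\qquad t\ge1 .
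\end{equation*}
Fix $m'\in(m_h,m)$, and let $t_1=1+C_1R'/h$ with $R'$ as in \eqref{eq:plateau}. Suppose that $\sup_xw(t_1,x)>m'$. Then $\tilde v(s+t_1)>m'$ on a ball of radius $R'$. By \eqref{eq:plateau}, the control $\psi\one_{[0,s]}$ is admissible for $f+h$, which contradicts $K'<\Gamma(h)$. Hence $w(t_1)\le m'<m$. Comparison with a spatially constant solution proves the claim.

\step{Step 2: Counting} Choose $I_1$ with $C_{T_1}\sqrt{I_1}\le\delta/4$. By Step~1 and \eqref{eq:free}, we have $v(k)\le a+\delta/2$ whenever $k\ge T_1$ and the action on $[k-T_1,k]$ is at most $I_1$. This excludes at most $T_1+T_1K'/I_1$ integers.
\end{proof}

We now transfer this statement to the stochastic equation. For a cube $\cC$, we write $3\cC$ for the concentric cube with three times the side length.

\begin{lemma}\label{lem:meta}
In the setting of Lemma~\ref{lem:return}, let $0<K<K'$ and $n_1\in\mathbb N$. For all large $R$, and then all small $\ep$, the following holds for every cube $\cC$ of side $R$, every initial condition $\phi$ and every integer $k\ge1$. The event
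\begin{equation*}
A_{k,\cC}=\Big\{u(k)\le a+\delta\text{ on }3\cC,\ \ \#\big\{1\le i\le2n_1:\ \sup_\cC u(k+i)>a+\delta\big\}>N_1\Big\}
\end{equation*}
has probability at most $e^{-K/\ep^2}$. If $\phi\le a$, the same is true for $k=0$.
\end{lemma}

\begin{proof}
By the Markov property we may assume that $k\in\{0,1\}$. Suppose that the bound fails, and apply Lemma~\ref{lem:tilt}. Let $x_0$ be the center of $\cC$. Since $\bQ(I(\psi)<K')\ge1-K/K'$, for small $\ep$ there is an outcome in $A_{k,\cC}$ such that
\begin{equation*}
I(\psi)<K',\qquad|\tilde\zeta_0|+|\tilde\zeta_k|\le\sqrt\ep\,(1+|x-x_0|)\quad\text{on }[k,k+2n_1]\times\R^d,
\end{equation*}
and such that the second bound holds for $\tilde\zeta_0$ on $[0,k]\times\R^d$ as well. We fix this outcome. Below, $C$ does not depend on $R$. By \eqref{eq:CS}, \eqref{eq:split} and the mirror image of Lemma~\ref{lem:local},
\begin{equation}\label{eq:start}
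u(k,x)\le C+C\sqrt\ep\,(1+|x-x_0|).
\end{equation}
For $k=0$ this is simply the hypothesis $\phi\le a$.

Controls are dense in $L^2(\R_+;\cH)$. Choose a control $\psi'$ with $I(\psi')\le K'$ and $I(\psi-\psi')\le\ep$, and set $g=\Lambda*\psi'$. After time $k$ we can write $u=U+\zeta$, where $U(k)=u(k)$ and
\begin{equation*}
\partial_tU=\tfrac12\Delta U+f(u)+\sigma(u)g,\qquad|\zeta|\le C\sqrt\ep\,(1+|x-x_0|).
\end{equation*}
Let $v$ solve the controlled equation with control $\psi'$, started from $a+\delta$ at time $k$. Set $w=(U-v)_+$. Since $|v|\le C$, Kato's inequality and \eqref{eq:f} give
\begin{equation*}
\partial_tw\le\tfrac12\Delta w+C(w+|\zeta|+|\zeta|^\nu)+C(w+|\zeta|)\,|g| .
\end{equation*}

We estimate $w$ with the weight $\mathsf w(x)=(1+\operatorname{dist}(x,\cC))^{\nu+\theta}$. Set $\mathsf N(t)=\sup_xw(t,x)/\mathsf w(x)$, which is finite because $u(t)\in C_\theta$. Since $w(k)=0$ on $3\cC$, inequality \eqref{eq:start} gives $\mathsf N(k)\le CR^{-1}+C_R\sqrt\ep$. We use two further bounds:
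\begin{equation*}
\int\varphi\,|g(s)|\le\|\varphi\|_\cH\|\psi'(s)\|_\cH\quad(\varphi\ge0),
\qquad
G(t,x-y)\mathsf w(y)\le C\,\mathsf w(x)G(2t,x-y).
\end{equation*}
The first follows from \eqref{eq:H}, and the second holds for $t\le2n_1$. Duhamel's formula, the Cauchy--Schwarz inequality and \eqref{eq:H} now yield
\begin{equation*}
\mathsf N(t)^2\le C\big(R^{-1}+C_R\sqrt\ep\big)^2+C\int_k^t\big(1+(t-s)^{\eta-1}\big)\mathsf N(s)^2\,ds .
\end{equation*}
By the singular Gronwall lemma, $\mathsf N\le C(R^{-1}+C_R\sqrt\ep)$. For $R$ large and then $\ep$ small, we get $u\le v+\delta/2$ on $[k,k+2n_1]\times\cC$. By Lemma~\ref{lem:return}, this outcome does not belong to $A_{k,\cC}$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:relax}}
Set $t=e^{\gamma/\ep^2}$. Suppose first that $\gamma>\Gamma/(d+1)$. Then $\varrho(t)\to0$, by \eqref{eq:rate} applied with a slightly smaller $\gamma$. Since $\mu_\ep$ concentrates at $b$, we get $u^\phi(t,x)\to b$ in probability.

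Now let $0<\gamma<\Gamma_*/(d+1)$. Choose $h>0$ small and $K,K'$ such that $(d+1)\gamma<K<K'<\Gamma(h)$. Let $\delta\le a_h-a$, let $N_1$ be given by Lemma~\ref{lem:return}, and fix $n_1>3^dN_1$. Tile $\R^d$ by cubes of side $R$, one of which is centered at $x$.

Say that $(i,\cC)$ is \emph{metastable} if $\sup_\cC u(k)>a+\delta$ for at most $N_1$ integers $k\in(in_1,(i+1)n_1]$. Let $E$ be the event that no $A_{k,\cC}$ occurs, for $0\le k\le t$ and for $\cC$ within $t$ tiles of $x$. By Lemma~\ref{lem:meta},
\begin{equation*}
\bP(E^c)\le Ct^{d+1}e^{-K/\ep^2}\longrightarrow0 .
\end{equation*}
On $E$, all the pairs $(0,\cC)$ in this range are metastable, because $\phi\le a$. Suppose that $(i,\cC')$ is metastable for the $3^d$ tiles $\cC'$ contained in $3\cC$. Since $n_1>3^dN_1$, there is an integer $k\in(in_1,(i+1)n_1]$ at which $u(k)\le a+\delta$ on $3\cC$. As $A_{k,\cC}$ does not occur, $(i+1,\cC)$ is metastable.

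By induction, on $E$ there is an integer $k\in[t-3n_1,t]$ with $u(k)\le a+\delta$ on the tile $\cC_x$ centered at $x$. By \eqref{eq:zeta}, with probability tending to $1$ all the fields $\zeta_{k'}$, for integers $k'\in[t-3n_1,t]$, are arbitrarily small on $[k',t]\times\cC_x$. The constant $a+\delta$ is a supersolution. For $R$ large, the mirror image of Lemma~\ref{lem:local} then gives $u(t,x)\le a+2\delta$.

For the lower bound, apply \eqref{eq:M} and Lemma~\ref{lem:local} on a long but fixed time interval ending at $t$. Comparison with the constant-in-space solution started from $-M$ gives $u(t,x)\ge a-\delta$ with probability tending to $1$. Since $\delta$ is arbitrarily small, $u^\phi(t,x)\to a$ in probability.

Comparing with the stationary solution, we get $\liminf_{\ep\to0}\varrho(t)\ge b-a$ in this second case. Together with the first case, this shows that
\begin{equation*}
\frac{\Gamma_*}{d+1}\le\liminf_{\ep\to0}\ep^2\log T_\ep\le\limsup_{\ep\to0}\ep^2\log T_\ep\le\frac{\Gamma}{d+1}.
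\end{equation*}
We apply this to each bistable drift $f+h$. A monotone function has at most countably many discontinuities, which proves \eqref{eq:avrami}. \qed

\appendix
\section{Proofs of the auxiliary lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:pos}]
Suppose first that $V$ is bounded, and regard $V,g,B$ as given. Replace the noise by $H_{1/n}\dot W$, whose covariance is smooth and bounded. The solution $w^n$ of the resulting linear equation is nonnegative. Indeed, It\^o's formula gives a Gronwall inequality for $\E\int e^{-\sqrt{1+|x|^2}}(w^n)_-^2\,dx$; this is the maximum principle for SPDEs, see \cite{Kr}.

The spectral measures of these noises are dominated by $\hat\Lambda$. Moreover
\begin{equation*}
\E\int_0^t\big\|(1-H_{1/n})\big(G(t-s,x-\cdot)Bw\big)\big\|_\cH^2\,ds\longrightarrow0
\end{equation*}
by dominated convergence. Gronwall's lemma in a weighted $L^2$ space shows that $w^n\to w$. Hence $w\ge0$.

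For a general $V$, let $w_n\ge0$ be the solution with potential $V_n=\max(V,-n)$. Then $w_n-w$ solves \eqref{eq:lin} with potential $V_n$, source $(V_n-V)w$ and zero initial condition. Split the source into its positive and negative parts and use the bounded case. This gives
\begin{equation*}
\E|w_n-w|(t)\le\int_0^te^{\kappa(t-s)}H_{t-s}\,\E\big[|Vw|\one_{\{V<-n\}}\big](s)\,ds\longrightarrow0 .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Take $x_0=0$, and write $u=U+\zeta$. On the set $\{v-U\ge2\omega\}$, the difference $v-u$ lies between $\frac12(v-U)$ and $\frac32(v-U)$. By \eqref{eq:f}, the function $w=e^{-2\kappa_gt}(v-U)$ therefore satisfies
\begin{equation*}
\partial_tw\le\tfrac12\Delta w-c_02^{-\nu}w^\nu\qquad\text{on }\{w>2\omega\}.
\end{equation*}
For a large constant $A=A(d,\nu,c_0)$, the functions $A\big(R/(R^2-|x|^2)\big)^\beta$ and $At^{-\beta/2}$ satisfy the reverse inequality, because $\beta\nu=\beta+2$. So do nonnegative constants and sums of such functions. The maximum principle gives
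\begin{equation*}
w\le2\omega+A\Big(\frac R{R^2-|x|^2}\Big)^\beta+\min\Big\{At^{-\beta/2},\ \sup_{B(0,R)}w(0)_+\Big\}.
\end{equation*}
We conclude by restricting to $|x|\le R/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
We may assume that $p$ is large. The field $Y=e^{-\kappa t}w$ is nonnegative and has a nonpositive drift. Hence
\begin{equation}\label{eq:Y}
0\le Y(t)\le H_{t-s}Y(s)+Z_s^{BY}(t),\qquad0\le s\le t<2 .
\end{equation}

\step{Step 1: Pointwise moments} Let $T<2$, $\lambda>0$, and $\xi'=\xi+\alpha(1+|\cdot|^2)^k$ with $\alpha>0$. Since $w$ is tempered, for $k$ large the quantity
\begin{equation*}
\mathsf N=\sup_{t\le T}\sup_xe^{-\lambda t}\|Y(t,x)\|_p/H_t\xi'(x)
\end{equation*}
is finite. The product $G(t-s,x-y)G(s,y-y')$ is $G(t,x-y')$ times a Gaussian density in $y$, with variance $s(t-s)/t$. By \eqref{eq:H},
\begin{equation*}
\big\|G(t-s,x-\cdot)H_s\xi'\big\|_\cH^2\le C\,\big(H_t\xi'(x)\big)^2\Big(1+\Big(\frac{s(t-s)}t\Big)^{\eta-1}\Big).
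\end{equation*}
The Burkholder and Minkowski inequalities, applied to \eqref{eq:Y} with $s=0$, give
\begin{equation*}
\mathsf N\le1+C\,\mathsf N\,\sup_{t\le2}\Big(\int_0^te^{-2\lambda(t-s)}\Big(1+\Big(\frac{s(t-s)}t\Big)^{\eta-1}\Big)ds\Big)^{1/2}.
\end{equation*}
The supremum tends to $0$ as $\lambda\to\infty$. Hence $\mathsf N\le2$ for a suitable $\lambda$. Letting $\alpha\to0$ and $T\to2$, we obtain $\|Y(t,x)\|_p\le CH_t\xi(x)$.

\step{Step 2: Local suprema} Set $\mathsf m(j)=\int(1+|j-y|)^{-d-1}\xi(y)\,dy$. By Step~1,
\begin{equation*}
\|Y(t,y)\|_p\le C\,\mathsf m(j)(1+|y-j|)^{d+1},\qquad t\in[\tfrac12,2),\ y\in\R^d,\ j\in\Z^d .
\end{equation*}
We use \eqref{eq:Y} with $s=\frac12$. On $[1,2)\times\square_j$, the first term is at most $C\int G(4,j-y)Y(\frac12,y)\,dy$. The second is controlled by \eqref{eq:conv}. We get $\|\sup_{[1,2)\times\square_j}Y\|_p\le C\mathsf m(j)$, and $\sum_j\mathsf m(j)\le C\int\xi$.
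\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sub}]
Minimize $\int_{B(0,R)}\big(\frac14|\nabla w|^2+F(w)-F(b)\big)$ among the functions equal to $-M$ on the boundary. The potential $F$ is decreasing on $(-\infty,-M]$ and minimal at $b$. By truncation, there is a minimizer $w$ with values in $[-M,b]$. It solves $\frac12\Delta w+f(w)=0$, and $w<b$ by the strong maximum principle.

A test function equal to $b$ on $B(0,R-1)$ shows that the minimum is $O(R^{d-1})$. Hence the set $\{w\le b-\delta/2\}$ has measure $O(R^{d-1})$. Interior gradient bounds are uniform in $R$. So for large $R$ there is a unit cube on which $w>b-\delta$. We translate this cube to $\square_0$, extend $w$ by $-M$, and call the result $\underline v$. It is a subsolution.

The solution $v$ started from $\underline v$ thus increases to a stationary solution $v_\infty$, with $a_-\le v_\infty\le b$. Suppose that a translate of $\underline v$ touches $v_\infty$ from below. The contact point lies inside the translated ball, because $v_\infty>-M$. By the strong maximum principle the two functions agree on this ball, which is impossible on its boundary. Sliding $\underline v$ continuously, we conclude that $v_\infty$ lies above all its translates. Hence $v_\infty\ge\max\underline v>b-\delta$. Since $f>0$ on $[b-\delta,b)$, comparison with a spatially constant solution gives $v_\infty=b$.
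\end{proof}

\end{document}
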